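# Optimal recovery of the eigenvalues of high-dimensional correlation matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** The eigenvalues of a correlation matrix are the basic output of principal component analysis. Much is known about how sampling distorts them in high dimensions, but much less about how far the distortion can be undone. We determine the minimax rate for recovering the spectrum of an arbitrary $p\times p$ correlation matrix from $n$ observations, with no spiked structure, no bound on the norm, and no relation between $p$ and $n$. For the mean absolute error of the eigenvalues, and for the uniform error of the proportions of variance explained, the rate is $\min\{1,\sqrt{p/n}/\log p\}$. Uniformly consistent recovery is therefore possible if and only if $n\gg p/\log^2p$. The upper bound needs only a fourth-moment condition, while the lower bound holds for Gaussian data. For correlation matrices of bounded norm we find a different rate, and we obtain its exact constant when $p/n$ diverges subpolynomially.

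## 1 Introduction

Principal Component Analysis (PCA) is commonly carried out on standardized variables. Its conclusions then rest on the eigenvalues of a correlation matrix, which give the scree plot and the proportion of variance explained by the leading components. When the number of variables $p$ is small compared with the sample size $n$, the sample eigenvalues are reliable. When $p$ and $n$ are comparable, they are spread over an interval even if all population eigenvalues are equal.

This distortion is now well described. For independent variables, the sample spectrum follows the Marchenko–Pastur law (Jiang, 2004), and its extremes follow the Tracy–Widom law (Bao, Pan and Zhou, 2012; Pillai and Yin, 2012), with further transitions under heavy tails (Li et al., 2026). For populations of bounded norm, El Karoui (2009) showed that sample correlation and sample covariance matrices agree to first order. Morales-Jimenez, Johnstone, McKay and Yang (2018) treated spiked correlation models, in which all but a fixed number of population eigenvalues equal one. With $p/n\to\gamma$, they found that a spike above $1+\sqrt\gamma$ produces a sample eigenvalue with Gaussian fluctuations of order $n^{-1/2}$, whereas the sample eigenvalue of a weaker spike converges to the edge of the bulk.

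For the user of PCA, the underlying question runs in the opposite direction: how accurately can the population eigenvalues be recovered, by any method, when no spiked structure is assumed? For covariance matrices, estimators based on inverting the Marchenko–Pastur equation were developed by El Karoui (2008), Mestre (2008), Bai, Chen and Yao (2010) and Ledoit and Wolf (2015). Koltchinskii (2024) studied smooth spectral functionals.

The closest work is that of Kong and Valiant (2017), who considered linear transforms of independent variables with bounded covariance norm. They estimated spectral moments by cycle statistics, and showed that consistent recovery is possible with $n=o(p)$. Their bound for the $k$th moment carries a factor $k^{O(k)}$, which leads to an error of order $\log\log p/\log p$ when $p\asymp n$. Lower bounds are available for related problems, such as estimating a single Schatten norm (Li, Nguyen and Woodruff, 2014) or detecting a single spike (Onatski, Moreira and Hallin, 2013). To our knowledge, the optimal rate for the whole spectrum has not been determined, even for bounded covariance matrices with $p=n$.

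Here we determine this rate over all correlation matrices, and over those of bounded norm, for every sample size.

*Technical contributions:* There are two main tools, both stated in Section 4. The first is a variance bound for unbiased estimators of spectral polynomials. It is expressed through divided differences, does not lose a factor $k^{O(k)}$, and tolerates large eigenvalues. The second is a total variation bound showing that of order $p$ subcritical spikes can be concealed simultaneously.

Several ideas come from earlier work. Our cycle statistics are fully symmetrized versions of those of Kong and Valiant (2017). The pairing of polynomial approximation with moment-matched priors is due to Lepski, Nemirovski and Spokoiny (1999) and Cai and Low (2011). It was developed for discrete distributions by Valiant and Valiant (2011), Wu and Yang (2016) and Han, Jiao and Weissman (2018). Reconstruction from damped Chebyshev moments is the kernel polynomial method; see Braverman, Krishnan and Musco (2022). Removal of large eigenvalues before moment estimation was used for quantum states by Pelecanos, Tan, Tang and Wright (2025). The second-moment formula for one spike is standard; see, e.g., Cai and Ma (2013).

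**Model G.** Let $x\in\mathbb R^p$ have mean zero and covariance $\Sigma$, with unknown positive variances. For a fixed $\kappa\ge2$, assume that

$$\operatorname{Var}(x^TAx)\le\kappa\,\|\Sigma^{1/2}A\Sigma^{1/2}\|_F^2\qquad\text{for all symmetric }A.\tag{1}$$

Let $\Gamma$ be the correlation matrix of $x$, with eigenvalues $\ell_1\ge\dots\ge\ell_p\ge0$. We observe $n$ i.i.d. copies of $x$.

Condition (1) is preserved by linear maps. It holds with $\kappa=2$ for Gaussian vectors. It also holds, for a suitable $\kappa$, for linear transforms of independent standardized variables with bounded fourth moments, and for Model M of Morales-Jimenez et al. (2018). An unknown mean can be removed by differencing pairs of observations, which preserves (1).

**Notation.** Put $\delta=\sqrt{p/n}$. For an estimate $\hat\ell\in\mathbb R^p$, define the losses

$$d_1(\hat\ell,\ell)=\frac1p\sum_{j=1}^p|\hat\ell_j-\ell_j|,\qquad d_{\rm cum}(\hat\ell,\ell)=\max_{k\le p}\frac1p\Big|\sum_{j\le k}(\hat\ell_j-\ell_j)\Big|\le d_1(\hat\ell,\ell).$$

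For ordered $\hat\ell$, the first is the Wasserstein distance between the spectral distributions. The second is the largest error in the cumulative proportion of variance explained.

Let $\mathcal P$ be the class of laws in Model G and $\mathcal G$ its Gaussian subclass. Let $\mathcal P_B$ and $\mathcal G_B$ be the subclasses with $\|\Gamma\|\le B$. For a class $\mathcal C$ and a loss $d$, the minimax risk is

$$\mathcal R(\mathcal C,d)=\inf_{\hat\ell}\sup_{\mathcal C}\mathbb E\,d(\hat\ell,\ell).$$

The operator, Frobenius and trace norms are written $\|\cdot\|$, $\|\cdot\|_F$ and $\|\cdot\|_*$. Positive constants $c,C$ never depend on $p$ or $n$.

## 2 Main results

Our first result places no restriction on the correlation matrix.

**Theorem 1.** *Assume Model G. There are constants $c,C,p_0$, depending only on $\kappa$, such that for all $p\ge p_0$ and $n\ge1$,*

$$c\min\Big\{1,\frac{\sqrt{p/n}}{\log p}\Big\}\le\mathcal R(\mathcal G,d_{\rm cum})\le\mathcal R(\mathcal P,d_1)\le C\min\Big\{1,\frac{\sqrt{p/n}}{\log p}\Big\}.$$

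Thus, for either loss, the sample size that is necessary and sufficient for a small error $\epsilon$ has order $p/(\epsilon\log p)^2$. The whole spectrum can be recovered while the sample correlation matrix has rank $o(p)$, but only if $n\gg p/\log^2p$.

When $p/n\to\gamma\in(0,\infty)$, the optimal error has order $1/\log p$. No method, including those based on the Marchenko–Pastur equation, can converge uniformly at a faster rate. This is in sharp contrast with the rate $n^{-1/2}$ for a supercritical spike. The least favourable populations in this regime are themselves spiked models, with about $p/2$ spikes, all subcritical.

A bound on the norm changes the answer when $p\gg n$.

**Theorem 2.** *Assume Model G and fix $B>1$.*

*(i) There are constants $c,C,p_0$, depending only on $\kappa$ and $B$, such that for all $p\ge p_0$ and $n\ge1$,*

$$c\min\Big\{1,\frac{\log(1+\delta)}{\log p}\Big\}\le\mathcal R(\mathcal G_B,d_{\rm cum})\le\mathcal R(\mathcal P_B,d_1)\le C\min\Big\{1,\frac{\log(1+\delta)}{\log p}\Big\}.$$

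*(ii) If $p/n\to\infty$ and $\log(p/n)=o(\log p)$, then*

$$\mathcal R(\mathcal G_B,d_1)\sim\mathcal R(\mathcal P_B,d_1)\sim\frac\pi4\sqrt{B-1}\;\frac{\log(p/n)}{\log p}.$$

The rates in the two theorems agree when $p\lesssim n$. Beyond that range they separate: under a norm bound, uniform consistency is possible exactly when $n\ge p^{1-o(1)}$. The proof shows why. Without the bound, about $n$ eigenvalues of size $p/n$ can mask the fine structure of all the others. Note also that the constant in (ii) does not depend on $\kappa$.

The estimators attaining these rates are explicit and invariant under rescaling of the variables. They involve U-statistics of growing order, and we make no claim about their computational cost.

*Outline.* Section 3 explains how eigenvalues are reconstructed from Chebyshev moments. Section 4 states the variance and total variation bounds. These are applied to the upper bounds in Section 5 and the lower bounds in Section 6, and are proved in Section 7.

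## 3 Preliminaries

**Perturbation bounds.** For symmetric matrices, the ordered eigenvalues satisfy the Lidskii–Mirsky inequality (Bhatia, 1997):

$$\sum_j|\lambda_j(A)-\lambda_j(A')|\le\|A-A'\|_*.\tag{2}$$

If $\Gamma$ is a correlation matrix, then $\|D\Gamma^{1/2}\|_F=\|D\|_F$ for every diagonal $D$. For diagonal $H$, the identity $H\Gamma H-\Gamma=(H-I)\Gamma H+\Gamma(H-I)$ therefore gives

$$\|H\Gamma H-\Gamma\|_*\le\|H-I\|_F\,(\|H\|_F+\sqrt p).\tag{3}$$

**Two summation methods.** Let $\psi(v)=\sum_{k\ge1}k^{-1}\sin kv$, which equals $(\pi-v)/2$ on $(0,2\pi)$. Given multipliers $\alpha_1,\dots,\alpha_{K-1}\in[0,1]$, set

$$e(v)=\psi(v)-\sum_{k<K}\alpha_k\frac{\sin kv}{k},\qquad I_0=\int_{-\pi}^{\pi}|e(v)|\,dv,\qquad I_1=\int_{-\pi}^{\pi}|e(v)\sin v|\,dv.$$

We use two classical choices; see DeVore and Lorentz (1993, Chapter 7).

The Jackson kernel $w_K$ is the probability density on $(-\pi,\pi)$ proportional to $\{\sin(\lceil K/2\rceil v/2)/\sin(v/2)\}^4$. It is an even trigonometric polynomial of degree less than $K$, and it satisfies

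$$\hat w_K(k):=\int w_K(v)\cos kv\,dv\in[0,1],\qquad w_K(0)\ge cK,\qquad\int v^2w_K(v)\,dv\le CK^{-2}.\tag{4}$$

The *Jackson multipliers* are $\alpha_k=\hat w_K(k)$. For these, $e=\psi-\psi*w_K$, so $e(v)=\pi\operatorname{sgn}(v)\int_{|v|}^\pi w_K$ on $(-\pi,\pi)$. Hence

$$I_0\le CK^{-1},\qquad I_1\le CK^{-2}.\tag{5}$$

The *Favard multipliers* are $\alpha_k=\frac{k\pi}{2K}\cot\frac{k\pi}{2K}$. For these,

$$I_0=\frac{\pi^2}{2K},\qquad I_1\le CK^{-3/2}.\tag{6}$$

The equality is the theorem of Favard, Akhiezer and Krein on best $L^1$ approximation of $\psi$. For the inequality, note that the sine coefficients of $e$ are $K^{-1}G(k/K)$, where $G(t)=1/t-\frac\pi2\cot\frac{\pi t}2$ on $[0,1]$ and $G(t)=1/t$ for $t\ge1$. The function $G$ is Lipschitz, with $G(0)=0$ and $G'\in L^2(0,\infty)$. Multiplication by $\sin v$ differences the coefficients, so Parseval's identity gives $\int|e(v)\sin v|^2dv\le CK^{-3}$.

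**Reconstruction from Chebyshev moments.** Let $\Omega$ be a symmetric matrix with eigenvalues $\omega_1\ge\dots\ge\omega_d$ in $[0,L]$, and let $N(x)=\#\{j:\omega_j>x\}$. Write $x=L\sin^2(u/2)$ and $\omega_j=L\sin^2(u_j/2)$, with $u,u_j\in[0,\pi]$. With $T_k$ the Chebyshev polynomial, define

$$f_k(x)=T_k(1-2x/L)=\cos ku.$$

For almost every $u$, we have $\mathbf 1\{u>u_j\}=\pi^{-1}[u+\psi(u+u_j)+\psi(u-u_j)]$. Consequently,

$$N(x)=d\Big(1-\frac u\pi\Big)-\frac2\pi\sum_{k\ge1}\frac{\sin ku}{k}\operatorname{tr}f_k(\Omega).$$

Given unbiased estimates $U_k$ of $\operatorname{tr}f_k(\Omega)$, put

$$\tilde N(x)=d\Big(1-\frac u\pi\Big)-\frac2\pi\sum_{k<K}\alpha_k\frac{\sin ku}{k}U_k=N(x)+\beta(x)+\zeta(x).$$

Here $\beta=\pi^{-1}\sum_j[e(u+u_j)+e(u-u_j)]$ is the bias, and $\zeta=\tilde N-\mathbb E\tilde N$. We have $dx=\frac L2\sin u\,du$ and $\frac L2\sin u_j=\sqrt{\omega_j(L-\omega_j)}$. Using $|\sin(u_j+v)|\le\sin u_j+|\sin v|$ for $\beta$, and orthogonality of the sines for $\zeta$, we obtain

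$$\int_0^L|\beta|\,dx\le\frac{I_0}\pi\sum_j\sqrt{\omega_j(L-\omega_j)}+\frac{dLI_1}{2\pi},\qquad\mathbb E\int_0^L\zeta^2dx\le\frac L\pi\sum_{k<K}\frac{\operatorname{Var}U_k}{k^2}.\tag{7}$$

Any function $F$ on $[0,L]$ yields ordered estimates $\hat\omega_j(F)=\int_0^L\min\{1,(F(x)-j+1)_+\}\,dx$. Since $\hat\omega_j(N)=\omega_j$,

$$\sum_j|\hat\omega_j(F)-\omega_j|\le\int_0^L|F-N|\,dx.\tag{8}$$

Finally, let $\bar N(x)$ be an integer nearest to $\tilde N(x)$. Because $N$ is integer valued, $|\bar N-N|\le2|\tilde N-N|\,\mathbf 1\{|\tilde N-N|\ge\frac12\}$. Considering the cases $|\beta|\ge|\zeta|$ and $|\beta|<|\zeta|$ gives

$$|\bar N-N|\le4|\beta|+16\zeta^2.\tag{9}$$

## 4 Results on cycle statistics and hidden spikes

### 4.1 Variance of cycle statistics

Let $y_1,\dots,y_n\in\mathbb R^d$, $d\le p$, be i.i.d. centered vectors with covariance $\Omega$, satisfying (1) with $\Omega$ in place of $\Sigma$. Write $(n)_m=n(n-1)\cdots(n-m+1)$. For a polynomial $f(x)=\sum_{m=0}^ka_mx^m$ with $k\le n$, define

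$$U(f)=a_0d+\sum_{m=1}^k\frac{a_m}{(n)_m}\sum_{i_1,\dots,i_m\text{ distinct}}\operatorname{tr}\big(y_{i_1}y_{i_1}^T\cdots y_{i_m}y_{i_m}^T\big).$$

By independence, $\mathbb EU(f)=\operatorname{tr}f(\Omega)$. Let $f[\,\cdot\,]$ denote divided differences.

**Proposition 3.** *Suppose that, for each $1\le m\le k$ and all indices $j_1,\dots,j_m$, the eigenvalues of $\Omega$ satisfy*

$$\big|f[\omega_{j_1},\dots,\omega_{j_m},\omega_{j_1}]\big|\prod_{a=1}^m\sqrt{\omega_{j_a}}\le c_m.$$

*Then*

$$\operatorname{Var}U(f)\le\sum_{m=1}^k2m\,c_m^2\Big(\frac{2\kappa\,(\operatorname{tr}\Omega+2m\|\Omega\|)}{n}\Big)^m.$$

For the polynomials $f_k$ of Section 3, this gives the following.

**Corollary 4.** *Let $1\le k\le n$.*

*(i) Suppose that $\operatorname{tr}\Omega\le2p$ and $4\|\Omega\|\le L\le p$, and that $z=k\delta/\sqrt L$ satisfies $z^2L\le p$. Then $\operatorname{Var}U(f_k)\le Cz^2\exp(C_1z)$, with constants depending only on $\kappa$.*

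*(ii) Suppose that $\|\Omega\|\le L$ and $\delta\ge1$. Then $\operatorname{Var}U(f_k)\le(C_2\delta)^{2k}$, where $C_2\ge1$ depends only on $\kappa$ and $L$.*

Part (i) is the source of the rate in Theorem 1. As a function of $\sqrt x$, the polynomial $f_k$ oscillates with frequency of order $k/\sqrt L$. Frequencies up to a small multiple of $(\log p)/\delta$ can therefore be estimated accurately.

### 4.2 Hidden spikes

Fix an integer $1\le q<p$, a level $b>0$, and two laws $\nu_0,\nu_1$ on $(-1,1)$. For $i=0,1$, let $\Pi_i$ be the law of

$$\Sigma=b\,O\operatorname{diag}(1+\theta_1,\dots,1+\theta_{p-q},1,\dots,1)\,O^T,\tag{10}$$

where the $\theta_j$ are i.i.d. from $\nu_i$ and $O$ is an independent Haar orthogonal matrix. Let $\mathbb P_i$ be the marginal law of $n$ independent $N(0,\Sigma)$ observations when $\Sigma\sim\Pi_i$. Write $\rm TV$ for the total variation distance between $\mathbb P_0$ and $\mathbb P_1$.

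**Proposition 5.** *Suppose that $\nu_0$ and $\nu_1$ have the same first $K$ moments.*

*(i) If both are supported in $[-a,a]$ and $a^2\max(1,n/q)\le\frac12$, then ${\rm TV}\le p\,2^{-K/2}$.*

*(ii) If $q\ge4n$ and $n\ge\max(2,K)$, then ${\rm TV}\le2p\,(3n/q)^{K/2}$.*

We apply this to the following laws, whose mean can be made small.

**Lemma 6.** *There are absolute constants $c,C,C_0$ with the following property. For every integer $K\ge1$ and every $u_0\in[C_0/K,\pi/2]$, there exist laws $\mu_0,\mu_1$ on $(0,1)$ with the same first $K$ moments, with mean at most $Cu_0^2$, and with*

$$\Big|\int|y-t|\,(\mu_0-\mu_1)(dy)\Big|\ge\frac{cu_0}K,\qquad t=\sin^2(u_0/2).$$

## 5 Proofs of the upper bounds

We suppose that $2n$ observations are available. Replacing $n$ by $\lfloor n/2\rfloor$ changes $\delta$ by a bounded factor, which affects none of the statements. Throughout, $p$ is large. The estimators are scale invariant, so we may take $\Sigma=\Gamma$. Note that the trivial estimate $(1,\dots,1)$ has loss at most $2$.

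### 5.1 Standardization

Let $S$ be the sample covariance matrix of the first $n$ observations. Put $H=\operatorname{diag}(S_{ii}^{-1/2})$, so that $R=HSH$ is their sample correlation matrix. If some $S_{ii}=0$, we return the trivial estimate. Conditionally on the first half of the sample, the vectors $Hx$ formed from the second half are i.i.d., have covariance $\tilde\Gamma=H\Gamma H$, and satisfy (1).

By (1), $\mathbb Ex_i^4\le1+\kappa$. Chernoff's bound and the inequality $\exp(-s)\le1-s+s^2/2$, $s\ge0$, give

$$\mathbb P\big(\min_iS_{ii}\le1-t\big)\le p\exp\Big(-\frac{nt^2}{2(1+\kappa)}\Big).\tag{11}$$

If $S_{ii}\ge\frac12$, then $H_{ii}^2\le2$ and $|H_{ii}-1|\le|S_{ii}-1|$. Since $\mathbb E(S_{ii}-1)^2\le\kappa/n$, it follows from (3) that

$$\mathbb E\,\|\tilde\Gamma-\Gamma\|_*\,\mathbf 1\{\min_iS_{ii}\ge\tfrac12\}\le Cp/\sqrt n.\tag{12}$$

### 5.2 Arbitrary correlation matrices (Theorem 1)

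Let $\epsilon=\min\{1,1/(4C_1)\}$. If $\delta>\epsilon\log p$, the trivial estimate suffices. We therefore assume that $\delta\le\epsilon\log p$, so that $n\ge p/\log^2p$.

By (1), $\mathbb E\|S-\Gamma\|_F^2\le n^{-1}\mathbb E\|x\|^4\le(1+\kappa)p^2/n$. Together with (11), this shows that the event

$$J=\{\min_iS_{ii}\ge\tfrac12,\ \|S-\Gamma\|_F\le p^{3/4}\}$$

satisfies $\mathbb P(J^c)\le p\exp(-cn)+C\sqrt p/n\le C\delta/\log p$.

**Removal of the largest eigenvalues.** Let $P$ be the projection onto the leading $r=\lceil p^{1/4}\rceil$ eigenvectors of $R$. Put $P^\perp=I-P$ and $\Omega=P^\perp\tilde\Gamma P^\perp$. On $J$ we have $\|\tilde\Gamma-R\|_F\le2\|S-\Gamma\|_F$. Since $\operatorname{tr}R=p$, it follows that

$$\operatorname{tr}\Omega\le2p,\qquad\|\Omega\|\le p/r+2p^{3/4}\le3p^{3/4}.$$

Because $PRP^\perp=0$, the matrix $\tilde\Gamma-(PRP+\Omega)$ is obtained from $\tilde\Gamma-R$ by deleting its $(P^\perp,P^\perp)$ block. It has rank at most $2r$, and hence

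$$\mathbb E\,\|\tilde\Gamma-(PRP+\Omega)\|_*\mathbf 1_J\le2\sqrt{2r}\;\mathbb E\|S-\Gamma\|_F\le C\delta p^{5/8}.\tag{13}$$

**Estimation of the remaining eigenvalues.** Condition on the first half of the sample and work on $J$. Regard $\Omega$ as a matrix on the range of $P^\perp$, of dimension $d=p-r$. From the second half, form $y_i=P^\perp Hx_{n+i}$ and $U_k=U(f_k)$. Apply the reconstruction of Section 3 with Jackson multipliers and

$$L=12p^{3/4},\qquad K=\big\lceil\epsilon\sqrt L\,(\log p)/\delta\big\rceil.$$

Then $\sqrt L\le K\le n$. By (5), (7) and $\sum_j\sqrt{\omega_j}\le\sqrt2\,p$,

$$\int|\beta|\,dx\le Cp\Big(\frac{\sqrt L}K+\frac L{K^2}\Big)\le\frac{Cp\delta}{\log p}.$$

For $k<K$ we have $z=k\delta/\sqrt L\le\epsilon\log p$. Corollary 4(i) thus applies and gives $\operatorname{Var}U_k\le Ck^2\delta^2p^{1/4}/L$. By (7),

$$\mathbb E\int\zeta^2dx\le CK\delta^2p^{1/4}\le C\delta p^{5/8}\log p.$$

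Combining these bounds with (8) and (9), we obtain

$$\mathbb E\sum_j|\hat\omega_j(\bar N)-\omega_j|\le Cp\delta/\log p.\tag{14}$$

**Conclusion.** Let $\hat\ell$ list, in decreasing order, the $r$ leading eigenvalues of $R$ together with the $\hat\omega_j(\bar N)$. Sorting two lists does not increase the $\ell^1$ distance between them. So (2) and (12)–(14) give $\mathbb E\,d_1(\hat\ell,\ell)\mathbf 1_J\le C\delta/\log p$.

If $\sum_j\hat\ell_j>2p$, then the loss exceeds $1$, and we replace $\hat\ell$ by the trivial estimate. This at most doubles the loss and ensures that it never exceeds $3$. The bound on $\mathbb P(J^c)$ completes the proof. ∎

### 5.3 Bounded norm (Theorem 2)

For $\delta\le2$, the upper bound in (i) follows from Theorem 1. For $\delta\ge p^{1/4}$ it is trivial. Suppose then that $2\le\delta\le p^{1/4}$, so that $n\ge\sqrt p$.

Fix $\eta\in(0,\frac12]$, on which constants may now depend, and put $L=(1+\eta)B$. On the event $J=\{\min_iS_{ii}\ge1/(1+\eta)\}$, the matrix $\Omega=\tilde\Gamma$ has norm at most $L$. By (11), $\mathbb P(J^c)\le p\exp(-cn)$. Use $y_i=Hx_{n+i}$ and the Favard multipliers, with

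$$K=\Big\lfloor\frac{(1-\eta)\log p}{\log(C_2\delta)}\Big\rfloor\in[1,n].$$

Set $\hat\ell_j=\hat\omega_j(\tilde N)\in[0,L]$.

By concavity, $\sqrt{\omega(L-\omega)}\le\sqrt{L-1}+c_L(\omega-1)$ for a real constant $c_L$. Also, $|\operatorname{tr}\Omega-p|\le\|\tilde\Gamma-\Gamma\|_*$. Hence (6) and (7) give, on $J$,

$$\int|\beta|\,dx\le\frac{\pi p\sqrt{L-1}}{2K}+C\|\tilde\Gamma-\Gamma\|_*+CpK^{-3/2}.$$

Corollary 4(ii), (7) and the Cauchy–Schwarz inequality give $\mathbb E\int|\zeta|\,dx\le C(C_2\delta)^K\le Cp^{1-\eta}$. By (2), (8) and (12), uniformly over $\mathcal P_B$,

$$\mathbb E\,d_1(\hat\ell,\ell)\le\frac{\pi\sqrt{L-1}}{2K}+C\big(K^{-3/2}+p^{-\eta}+n^{-1/2}\big).$$

Taking $\eta=\frac12$ proves the upper bound in (i). In the regime of (ii), $K\sim2(1-\eta)\log p/\log(p/n)\to\infty$. Letting $\eta\downarrow0$ after $p\to\infty$ proves the upper bound in (ii). ∎

## 6 Proofs of the lower bounds

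### 6.1 From covariance to correlation

Consider the priors (10), with $\nu_0$ and $\nu_1$ having the same mean. Let $s_1,\dots,s_p$ be the eigenvalues of $\Sigma$, listed as in (10), and let $\bar s=\mathbb E\operatorname{tr}\Sigma/p$. This number is the same under both priors. Suppose that $|s_j/\bar s-1|\le\rho$ for all $j$. For a 1-Lipschitz function $g$, put

$$\phi(\Gamma)=\frac1p\sum_jg(\ell_j),\qquad\phi_i=\mathbb E_{\Pi_i}\frac1p\sum_jg(s_j/\bar s).$$

**Lemma 7.** *Every estimator $\hat\phi$ satisfies*

$$\max_{i=0,1}\mathbb E_{\Pi_i}|\hat\phi-\phi(\Gamma)|\ge\tfrac12|\phi_0-\phi_1|\,(1-{\rm TV})-C\rho/\sqrt p.$$

*Proof.* Write $\Sigma/\bar s=H\Gamma H$, with $H_{jj}^2=\Sigma_{jj}/\bar s$. Given the eigenvalues, $H_{jj}^2$ is a quadratic form in a uniform unit vector. Its conditional variance is at most $2\rho^2/(p+2)$. Its conditional mean $\operatorname{tr}\Sigma/(p\bar s)$ has mean $1$ and variance at most $\rho^2/p$. Therefore $\mathbb E\|H-I\|_F^2\le3\rho^2$ and $\mathbb E\|H\|_F^2=p$. By (2) and (3),

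$$\mathbb E\Big|\phi(\Gamma)-\frac1p\sum_jg(s_j/\bar s)\Big|\le C\rho/\sqrt p.$$

The $s_j$ are independent, so it follows that $\mathbb E_{\Pi_i}|\phi(\Gamma)-\phi_i|\le C\rho/\sqrt p$. To finish, integrate the inequality $|\hat\phi-\phi_0|+|\hat\phi-\phi_1|\ge|\phi_0-\phi_1|$ against $\min(\mathbb P_0,\mathbb P_1)$, which has mass $1-\rm TV$. ∎

For $g(x)=(x-\tau)_+$, we have $\phi(\Gamma)=\max_{0\le k\le p}p^{-1}\sum_{j\le k}(\ell_j-\tau)$. Substituting $\hat\ell$ in this formula gives an estimate of $\phi(\Gamma)$ with error at most $d_{\rm cum}(\hat\ell,\ell)$. For this $g$, Lemma 7 therefore bounds the $d_{\rm cum}$ risk from below. For general $g$, it bounds the $d_1$ risk.

### 6.2 Arbitrary correlation matrices (Theorem 1)

Let $K=\lceil C_3\log p\rceil$, where $C_3=\max(4,C_0)$. Then $2p\,2^{-K/2}\le\frac12$ for large $p$. The laws in Lemma 6 have equal means, so their integrals of $(y-t)_+$ and of $(t-y)_+$ each differ by at least $cu_0/(2K)$.

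**The case $\delta\le4$.** Fix $a_0\in(0,\frac12]$ and put $a=a_0\min(1,\delta)$. Take $q=\lceil p/2\rceil$ and $b=1$. Let $\theta=-ay$, where $y\sim\mu_i$ from Lemma 6 with $u_0=\pi/2$. Since $a^2\max(1,n/q)\le\frac12$, Proposition 5(i) gives ${\rm TV}\le\frac12$.

Here $\bar s\in[\frac12,1]$, and we may take $\rho=2a$. With $\tau=(1-at)/\bar s$, we get $|\phi_0-\phi_1|\ge ca/K$. By Lemma 7,

$$\mathcal R(\mathcal G,d_{\rm cum})\ge ca/K-Ca/\sqrt p\ge c'\delta/\log p.$$

**The case $4<\delta\le\log p$.** Take $q=6n<p/2$ and $b=p/q=\delta^2/6$. Let $\theta=y-1$, where $y\sim\mu_i$ from Lemma 6 with $u_0=b^{-1/2}\in[C_0/K,\pi/2]$. Thus $\Sigma$ has $6n$ eigenvalues equal to $b$, and the others are distributed as $by$. Since $n\ge p/\log^2p\ge K$, Proposition 5(ii) gives ${\rm TV}\le\frac12$.

The mean of $by$ is at most $Cbu_0^2=C$. Hence $1\le\bar s\le1+C$, and we may take $\rho=b\le\log^2p$. With $\tau=bt/\bar s$, we get $|\phi_0-\phi_1|\ge cbu_0/K\ge c'\delta/\log p$. This dominates $\rho/\sqrt p$, and Lemma 7 gives the claim.

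**The case $\delta>\log p$.** The minimax risk is nonincreasing in $n$. The previous case, with sample size $\lceil p/\log^2p\rceil$, bounds it below by a positive constant. ∎

### 6.3 Bounded norm (Theorem 2(i))

Choose $a_0=\min(\frac12,1-1/B)$. For the priors in the first case of Section 6.2, the eigenvalues of $\Sigma$ lie in $[1-a,1]$, and so do its diagonal entries. Hence $\|\Gamma\|\le B$, which settles the range $\delta\le4$.

For $4<\delta\le p^{1/4}$, use the same construction with $a=a_0$ and $K=\lceil C_0+8\log p/\log\delta\rceil\le n$. Now $q\ge4n$ and $3n/q\le6/\delta^2\le\delta^{-1/2}$, so Proposition 5(ii) gives ${\rm TV}\le2/p$. Lemma 7 then yields a risk of at least $c/K-C/\sqrt p\ge c'\log\delta/\log p$. The range $\delta>p^{1/4}$ follows by monotonicity in $n$. ∎

### 6.4 The exact constant (Theorem 2(ii))

Fix $\eta>0$ small enough that $b=(1-\eta)B>1$, and put

$$q=\lceil\eta p\rceil,\qquad K=\Big\lceil\frac{(1+\eta)\log p}{\log\delta}\Big\rceil,\qquad K'=\lceil\eta K\rceil,\qquad M=K+K'.$$

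Let $s(u)=\eta+(b-\eta)\sin^2(u/2)$, and choose $u_0\in(0,\pi)$ with $s(u_0)=1$. Then $s'(u_0)=\sqrt{(1-\eta)(b-1)}$.

For $i=0,1$, let $u$ take values in the grid $\mathcal U_i=\{(2j+i)\pi/M:0\le j<M\}$, with probabilities $(2\pi/M)\,w_{K'}(u-u_0)$. Let $\nu_i$ be the law of $s(u)/b-1$. Both grids integrate trigonometric polynomials of degree less than $M$ exactly. It follows that the probabilities sum to one, and that $\nu_0$ and $\nu_1$ have the same first $K$ moments. By (4), it also follows that $\mathbb E[1-\cos(u-u_0)]\le C/K'^2\to0$.

Since $\delta\to\infty$ and $n=p^{1-o(1)}$, Proposition 5(ii) applies and gives

$${\rm TV}\le2p\,\{3/(\eta\delta^2)\}^{K/2}\to0.$$

Moreover, $\bar s=1+\eta(b-1)+o(1)$, and $\rho$ is bounded.

Take the 1-Lipschitz function $g(x)=\operatorname{dist}(\bar sx,\,s(\mathcal U_0))/\bar s$. Then $g(s(u)/\bar s)=0$ for $u\in\mathcal U_0$. The set $\mathcal U_0$ is invariant under $u\mapsto-u$ modulo $2\pi$, and $s$ is increasing on $[0,\pi]$. So for $u\in\mathcal U_1$ with $u\to u_0$, we have $g(s(u)/\bar s)\sim\pi s'(u_0)/(M\bar s)$. Hence

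$$\phi_1-\phi_0\ge(1-\eta-o(1))\,\frac{\pi s'(u_0)}{M\bar s}.$$

It remains to check that the priors concentrate on $\mathcal G_B$. By Hoeffding's inequality and concentration on the sphere, $\min_j\Sigma_{jj}\ge1-\eta$ outside an event of probability at most $Cp\exp(-cp)$. When this holds, $\|\Gamma\|\le b/(1-\eta)=B$. We may assume that estimators take values in $[0,B]^p$, so the exceptional event contributes negligibly to the Bayes risk. Lemma 7 now gives

$$\mathcal R(\mathcal G_B,d_1)\ge(1-O(\eta)-o(1))\,\frac{\pi\sqrt{B-1}}2\,\frac{\log\delta}{\log p}.$$

Since $\log\delta=\frac12\log(p/n)$, letting $\eta\downarrow0$ completes the proof. ∎

## 7 Proofs of the results on cycle statistics and hidden spikes

### 7.1 Proof of Proposition 3 (variance bound)

Work in an eigenbasis of $\Omega$. The part of $\operatorname{tr}f(\Omega+A)$ that is homogeneous of degree $m\ge1$ in $A$ is

$$\sum_{j_1,\dots,j_m}f[\omega_{j_1},\dots,\omega_{j_m},\omega_{j_1}]\,A_{j_1j_2}A_{j_2j_3}\cdots A_{j_mj_1}.$$

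Let $Q_m$ be the associated symmetric $m$-linear form. Substituting $y_iy_i^T=\Omega+A_i$ in $U(f)$ gives the Hoeffding decomposition

$$U(f)-\operatorname{tr}f(\Omega)=\sum_{m=1}^k\frac1{(n)_m}\sum_{i_1,\dots,i_m\text{ distinct}}Q_m[A_{i_1},\dots,A_{i_m}].$$

Terms with different index sets are uncorrelated, so

$$\operatorname{Var}U(f)=\sum_{m=1}^k\frac{m!}{(n)_m}\,\mathbb E\,Q_m[A_1,\dots,A_m]^2.\tag{15}$$

Let $W^1,\dots,W^m$ be independent centered symmetric Gaussian matrices with

$$\mathbb EW_{ij}W_{i'j'}=\mathbf 1\{i=i',j=j'\}+\mathbf 1\{i=j',j=i'\}.$$

Condition (1) says that every linear functional of $A_a$ has variance at most $\kappa/2$ times that of the same functional of $\Omega^{1/2}W^a\Omega^{1/2}$. Replacing the arguments of $Q_m$ one at a time, we get $\mathbb EQ_m[A_1,\dots,A_m]^2\le(\kappa/2)^m\,\mathbb EZ^2$, where, with $j_{m+1}=j_1$,

$$Z=\frac1{m!}\sum_{\sigma\in S_m}\sum_{j_1,\dots,j_m}f[\omega_{j_1},\dots,\omega_{j_m},\omega_{j_1}]\prod_a\omega_{j_a}\prod_aW^{\sigma(a)}_{j_aj_{a+1}}.$$

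All mixed moments of the Gaussian entries are nonnegative. We may therefore bound $\mathbb EZ^2$ by replacing each coefficient $f[\cdots]\prod_a\omega_{j_a}$ with its majorant $c_m\prod_a\sqrt{\omega_{j_a}}$.

We evaluate the resulting expectation by Wick's formula. A product of $m$ matrix entries has $2m$ index slots. The trace joins these slots by a perfect matching $\mathfrak m$, and each edge of $\mathfrak m$ carries a weight $\sqrt{\omega_j}$. The bound on $m!\,\mathbb EZ^2$ is a sum over the $2^mm!$ ways of pairing the factors of two such products, with an orientation for each pair.

Each way transports the matching of the second product to a perfect matching $\mathfrak m'$ of the slots of the first. The index is constant along each cycle of $\mathfrak m\cup\mathfrak m'$, so a cycle with $2l$ edges contributes $\operatorname{tr}\Omega^l$. A given $\mathfrak m'$ arises in at most $2m$ ways. Indeed, the second product forms a single cycle, so the pairing is determined by $\mathfrak m'$ and the image of one slot. Therefore

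$$m!\,\mathbb EZ^2\le2m\,c_m^2\sum_{\mathfrak m'}\ \prod_{\text{cycles of }\mathfrak m\cup\mathfrak m'}\operatorname{tr}\Omega^l=2m\,c_m^2\;\mathbb E(\xi^T\Omega\xi)^m.$$

Here the sum runs over all perfect matchings, $\xi\sim N(0,I_d)$, and the equality is again Wick's formula.

Gaussian integration by parts gives

$$\mathbb E(\xi^T\Omega\xi)^m\le\big(\operatorname{tr}\Omega+2(m-1)\|\Omega\|\big)\,\mathbb E(\xi^T\Omega\xi)^{m-1}.$$

Hence $\mathbb E(\xi^T\Omega\xi)^m\le(\operatorname{tr}\Omega+2m\|\Omega\|)^m$. Inserting these bounds in (15) and using $(n)_m\ge(n/4)^m$ proves the proposition. ∎

### 7.2 Proof of Corollary 4

(i) Fix $1\le m\le k$, and put $r_a=\sqrt{\omega_{j_a}}\le\sqrt L/2$ and $h=m\sqrt L/(4k)$. Let $\mathcal C$ be the boundary of the rectangle $|\operatorname{Re}s|\le\sqrt L/2+h$, $|\operatorname{Im}s|\le h$. Its image under $s\mapsto s^2$ winds twice around each $\omega_{j_a}$, so

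$$f_k[\omega_{j_1},\dots,\omega_{j_m},\omega_{j_1}]=\frac1{2\pi i}\oint_{\mathcal C}\frac{s\,f_k(s^2)\,ds}{(s^2-r_1^2)\prod_{a=1}^m(s^2-r_a^2)}.$$

We have $|f_k(s^2)|=|T_{2k}(s/\sqrt L)|$. If $|\operatorname{Re}v|\le\frac34$, then $|\operatorname{Im}\arccos v|\le|\operatorname{Im}v|/\sqrt{1-(\operatorname{Re}v)^2}\le2|\operatorname{Im}v|$. It follows that $|f_k(s^2)|\le\exp(m)$ on $\mathcal C$.

Put $D_a(s)=\min(|s-r_a|,|s+r_a|)$. On $\mathcal C$ we have $D_a(s)\ge h$ and $|s^2-r_a^2|\ge D_a(s)\max(|s|,r_a)$. After multiplication by $\prod_ar_a$, the integrand is thus at most $\exp(m)\,h^{1-m}D_1(s)^{-2}$ in modulus. Since $\oint D_1(s)^{-2}|ds|\le C/h$, we may take

$$c_m=C\exp(m)\,h^{-m}\le\Big(\frac{C'k}{m\sqrt L}\Big)^m.$$

Proposition 3 now gives

$$\operatorname{Var}U(f_k)\le\sum_{m\ge1}\Big(\frac{Cz}m\Big)^{2m}\Big(1+\frac{mL}p\Big)^m\le\sum_{m\ge1}\Big(\frac{C'z}m\Big)^{2m}+\sum_{m\ge1}\Big(\frac{C'z^2L}{mp}\Big)^m.$$

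For $a\ge0$ we have $\sum_{m\ge1}(a/m)^m\le a\exp(a)$. So the first sum is at most $(C'z)^2\exp(2C'z)$. The second is at most $C''z^2$, because $z^2L\le p$ and $L\le p$.

(ii) Within distance $1$ of $[0,L]$ we have $|f_k|\le C^k$. By Cauchy's estimates, all divided differences of $f_k$ on $[0,L]$ are bounded by $C^k$. After enlarging $C$, we may take $c_m=C^k$. Since $\operatorname{tr}\Omega\le Lp$ and $m\le n\le p$, Proposition 3 gives the result. ∎

### 7.3 Proof of Proposition 5 (total variation bound)

We change the laws of $\theta_1,\dots,\theta_{p-q}$ from $\nu_0$ to $\nu_1$ one at a time. To bound the total variation distance in a single step, reveal all the other $\theta_j$ together with their eigenvectors. This can only increase the distance.

Along the revealed directions, the data have the same law before and after the step, and they are independent of the remaining coordinates. The orthogonal complement has dimension $q+1$. There, after division by $\sqrt b$, the data are $n$ Gaussian vectors with covariance $I+\theta vv^T$, where $v$ is uniform on the unit sphere and $\theta\sim\nu_i$.

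Let $\Lambda_{\theta,v}$ be the likelihood ratio of these data with respect to $N(0,I_{q+1})^{\otimes n}$, and let $\Lambda_i$ be its average over $v$ and $\theta\sim\nu_i$. Under this reference law, a Gaussian integral gives, for $|\theta|,|\theta'|<1$,

$$\mathbb E\,\Lambda_{\theta,v}\Lambda_{\theta',v'}=\big(1-\theta\theta'\langle v,v'\rangle^2\big)^{-n/2}.$$

For independent uniform vectors, $\mathbb E\langle v,v'\rangle^{2k}=\prod_{l=0}^{k-1}(1+2l)/(q+1+2l)$. The binomial series therefore yields

$$\mathbb E(\Lambda_0-\Lambda_1)^2\le\sum_{k>K}t_k\Big(\int\theta^k\,(\nu_0-\nu_1)(d\theta)\Big)^2,\qquad t_k=\prod_{l=0}^{k-1}\frac{n+2l}{q+2l}.$$

Absolute convergence of the expansion follows from the estimates below. The distance in one step is at most $\frac12\{\mathbb E(\Lambda_0-\Lambda_1)^2\}^{1/2}$. Taking $a=1$ in case (ii), we conclude that

$${\rm TV}\le p\Big(\sum_{k>K}a^{2k}t_k\Big)^{1/2}.$$

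In case (i), $t_k\le\max(1,n/q)^k$, so the sum is at most $2^{-K}$. In case (ii), the identity

$$(q+2k-2)\,t_k-(q+2k)\,t_{k+1}=(q-n-2)\,t_k$$

telescopes to give

$$\sum_{k\ge K}t_k\le\frac{q+2K-2}{q-n-2}\,t_K\le3\Big(\frac{3n}q\Big)^K.$$

This proves both claims. ∎

### 7.4 Proof of Lemma 6

Let $v\in(-\pi,\pi)$ have density $w_K(v)\{1+(-1)^i\cos2Kv\}$, and let $\mu_i$ be the law of $y=\sin^2((u_0+v)/2)$. For $0\le k\le K$, the trigonometric polynomial $y^kw_K(v)$ has degree less than $2K$. So $\mu_0$ and $\mu_1$ are probability laws with the same first $K$ moments. By (4), their mean is at most $C(u_0^2+K^{-2})\le C'u_0^2$, provided $C_0\ge1$.

Next,

$$|y-t|=|\sin(u_0+v/2)\sin(v/2)|=\sin u_0\,|\sin(v/2)|+O(v^2).$$

For integers $j$, we have $\int_{-\pi}^\pi|\sin(v/2)|\cos jv\,dv=-4/(4j^2-1)$. Since $\hat w_K\ge0$, it follows that

$$\int_{-\pi}^\pi|\sin(v/2)|\,w_K(v)\cos2Kv\,dv=-\frac1{2\pi}\sum_{|k|<K}\frac{4\hat w_K(k)}{4(2K+k)^2-1}\le-\frac{w_K(0)}{9K^2}\le-\frac cK.$$

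Using (4) once more for the error term, we obtain

$$\Big|\int|y-t|\,(\mu_0-\mu_1)(dy)\Big|\ge\frac{c\sin u_0}K-\frac C{K^2}.$$

This is at least $c'u_0/K$ when $C_0$ is large enough. ∎
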